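# A streaming dichotomy for all constraint satisfaction problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how well every finite constraint satisfaction problem (CSP) can be approximated by single-pass streaming algorithms in $o(\sqrt n)$ space. Each CSP has a threshold such that all smaller ratios are achievable in $O(\log n)$ space, while all larger ratios require $\Omega(\sqrt n)$ space. A dichotomy of this generality was previously known only for sketching algorithms. For symmetric Boolean predicates we show that the two thresholds coincide; in particular, the streaming threshold of Max-3AND is $2/9$. We also show that monarchy predicates of arity at least five are approximation-resistant for streaming. In general, however, the thresholds differ: we give a CSP with sketching threshold at most $1/4$ and streaming threshold at least $15/58$.

## 1 Introduction

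A *streaming algorithm* for a CSP reads a list of constraints on $n$ variables once, using little memory, and estimates the largest fraction of them that one assignment can satisfy. Most of what is known about very small memory concerns *sketching* algorithms, whose summaries of two lists can be merged. A general streaming algorithm has a further ability: it can select a constraint and then watch its variables for the rest of the stream. We ask what this ability is worth.

> *For each CSP, which approximation ratios can streaming algorithms achieve in $o(\sqrt n)$ space, and do they ever beat sketching algorithms?*

### 1.1 Summary of prior work

Kapralov, Khanna, and Sudan [KKS15] proved that beating $1/2$ for Max-Cut takes $\Omega(\sqrt n)$ space. Following [GVV17], Chou, Golovnev, and Velusamy [CGV20] located the threshold of Max-DiCut at $4/9$. Chou, Golovnev, Sudan, and Velusamy [CGSV21, CGSV24] then found, for every CSP, the threshold separating polylogarithmic-space sketches from $\Omega(\sqrt n)$-space sketches. Their lower bound extends to streaming when the hard distributions form a so-called *padded one-wise pair*.

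Singer's thesis [Sin22], presenting joint work [BHP+22], computes the sketching threshold of Max-$k$AND. With $\alpha'_k=2^{-(k-1)}(1-k^{-2})^{(k-1)/2}$, it is $\alpha'_k$ for odd $k$ and $2\alpha'_{k+1}$ for even $k$. For $k=3$ this is $2/9$. Padded one-wise pairs give a streaming bound of about $0.2362$, and provably cannot reach $2/9$. Closing this gap is [Sin22, Open Problem 4] and [Sin25, Conjecture 6]; the latter work reports Saxena's unpublished finding that streaming algorithms can distinguish the known hard instances. Similarly, monarchy predicates resist sketching [CGS+22], and are conjectured to resist streaming [Sin25, Conjecture 7]. Whether streaming outperforms sketching for any CSP is listed as open in [STV26].

Two neighboring regimes were settled recently. The basic linear program gives the threshold for multi-pass algorithms [FMW25] and for single-pass algorithms with $o(n)$ space [ABF26, FMW26, STV26]. It does not govern our regime: for Max-DiCut, its threshold is $1/2$.

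### 1.2 Contributions and outline

**The dichotomy.** Our main result applies to every predicate family and every single-pass algorithm.

**Theorem 1.1.** *For every finite predicate family $\mathcal F$ there is a number $\alpha_{\rm str}(\mathcal F)$, computable to any precision, such that for every $\epsilon>0$:*

1. *An $O(\log n)$-space streaming algorithm $(\alpha_{\rm str}(\mathcal F)-\epsilon)$-approximates Max-CSP$(\mathcal F)$.*
2. *Every streaming $(\alpha_{\rm str}(\mathcal F)+\epsilon)$-approximation uses $\Omega(\sqrt n)$ space.*

*Moreover, for all $\beta<\gamma$, either $(\beta,\gamma)$-Max-CSP$(\mathcal F)$ has an $O(\log n)$-space streaming algorithm, or $(\beta+\epsilon,\gamma-\epsilon)$-Max-CSP$(\mathcal F)$ requires $\Omega(\sqrt n)$ streaming space for every $\epsilon>0$.*

We define the threshold in §3 and prove the theorem in §§3–6.

**Symmetric Boolean predicates.** In §7 we show that the sketching thresholds computed in [Sin22, BHP+22] are all streaming thresholds. This resolves the Max-3AND conjecture.

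**Theorem 1.2.** *Let $f:\{\pm1\}^k\to\{0,1\}$ be symmetric, or more generally invariant under a transitive group of coordinate permutations. For $f$ applied to literals, the streaming and sketching thresholds are equal. In particular, the streaming threshold of Max-$k$AND is $\alpha'_k$ for odd $k$ and $2\alpha'_{k+1}$ for even $k$.*

**Monarchy.** The predicate $\mathrm{Mon}_k(y_0,\dots,y_{k-1})$ holds iff $(k-2)y_0+y_1+\dots+y_{k-1}>0$. In §8 we prove the monarchy conjecture.

**Theorem 1.3.** *For $k\ge5$ and $\epsilon>0$, the $(\frac12+\epsilon,1-\epsilon)$ gap problem for $\mathrm{Mon}_k$ on literals requires $\Omega(\sqrt n)$ streaming space.*

**A separation.** The *rainbow* family consists of the predicates $f_c(a,b)=\mathbf 1[\{a,b,c\}=\mathbb Z_3]$ for $c\in\mathbb Z_3$. In §9 we use it to show that the sketching criterion does not extend to streaming in general.

**Theorem 1.4.** *For the rainbow family, $\alpha_{\rm str}\ge15/58$, while every sketching $(\frac14+\epsilon)$-approximation uses $\Omega(\sqrt n)$ space.*

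### 1.3 Main ideas and their sources

Our hard instances limit what the remainder of the stream reveals about a variable. The central step (§5) takes a structure in which each variable has its own order of events and schedules it into a bounded number of global phases. This lets us build hard instances one variable at a time. It also bounds the depth to which an algorithm needs to explore, which is why our upper and lower bounds meet.

The orthogonality between scales used in §5 is borrowed from gap instances for ordering CSPs [GHM+11]; see also [Dru13]. The argument in §4 is a relative-entropy form of the hybrid argument of [KKS15], with a level inequality as in [GKK+08]. Pairing local algorithms with random lifts of gap instances follows [SSSV25, FMW25]. In §6 we also adapt Trevisan's degree reduction [Tre01] and the telescoping estimator of [AMS99].

## 2 Preliminaries

### 2.1 CSPs and streaming algorithms

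Let $\mathcal F$ be a finite set of predicates $f:[q]^k\to\{0,1\}$, none identically zero. An instance $\Psi$ is a sequence of $m\le n^{O(1)}$ constraints, each applying a predicate to $k$ distinct variables. Integer weights are treated as repetitions. The value $\mathrm{val}_\Psi\ge q^{-k}$ is the largest fraction of constraints satisfied by one assignment.

An $\alpha$-approximation outputs a number in $[\alpha\,\mathrm{val}_\Psi,\mathrm{val}_\Psi]$. The $(\beta,\gamma)$ problem is to distinguish $\mathrm{val}_\Psi\le\beta$ from $\mathrm{val}_\Psi\ge\gamma$. Algorithms make one pass in adversarial order, succeed with probability $2/3$, and have no time limit. Implicit constants may depend on $\mathcal F$ and on error parameters.

For distributions $\mu_1,\dots,\mu_k\in\Delta([q])$, let $f(\mu_1,\dots,\mu_k)$ be the expectation of $f$ under their product. Let $\bar f(\mu_1,\dots,\mu_k)$ be its largest expectation under any coupling. By linear programming duality there is a bounded polytope $\Lambda_f\subset(\mathbb R^q)^k$ with
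$$\bar f(\mu_1,\dots,\mu_k)=\min_{\lambda\in\Lambda_f}\sum_{i}\langle\lambda_i,\mu_i\rangle. \tag{2.1}$$
In particular, $\bar f$ is concave. We identify a distribution on $\{\pm1\}$ with its mean.

### 2.2 The sketching results

**Theorem 2.1 ([CGSV24]).** *Let $\mathcal D_Y,\mathcal D_N$ be distributions on pairs $(f,\mathbf a)\in\mathcal F\times[q]^k$ that give the same law to $(f,a_i)$ for every $i$. Put*
$$\gamma=\mathbb E_{\mathcal D_Y}f(\mathbf a),\qquad \beta=\max_{p:[q]\to\Delta([q])}\mathbb E_{\mathcal D_N}f(p(a_1),\dots,p(a_k)).$$
*For every $\epsilon>0$, sketching algorithms for the $(\beta+\epsilon,\gamma-\epsilon)$ problem need $\Omega(\sqrt n)$ space.*

Applying $f:\{\pm1\}^k\to\{0,1\}$ *to literals* means using all predicates $f(s_1y_1,\dots,s_ky_k)$ with $\mathbf s\in\{\pm1\}^k$. For $\mathcal D\in\Delta(\{\pm1\}^k)$, set $\gamma_f(\mathcal D)=\mathbb E f(\mathbf a)$ and $\beta_f(\mathcal D)=\max_{z\in[-1,1]}\mathbb E f(z\mathbf a)$. By [CGSV21], the sketching threshold of this CSP is
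$$\alpha(f)=\inf\ \beta_f(\mathcal D_N)/\gamma_f(\mathcal D_Y), \tag{2.2}$$
over pairs with the same mean vector, and all smaller ratios are achievable in $O(\log n)$ space.

### 2.3 A level inequality

Write $\varphi=\sum_{I\subseteq[n]}\varphi^{=I}$ for the orthogonal decomposition of a function on a product probability space [OD14, §8.3].

**Lemma 2.2.** *Let $\theta$ have $n$ independent coordinates, each of whose atoms has probability at least $\pi_0$. Let $S$ be a random variable with at most $2^s$ values, and let $\varphi_S$ be the density of $\theta$ given $S$, relative to the law of $\theta$. Then for every $\ell$,*
$$\mathbb E_S\sum_{|I|=\ell}\|\varphi_S^{=I}\|_2^2\le4\big((s+3)/\pi_0\big)^\ell .$$

*Proof.* The general hypercontractivity theorem [OD14, Chapter 10] says that $\sum_I\varrho^{2|I|}\|\varphi^{=I}\|_2^2\le\|\varphi\|_{p/(p-1)}^2$ whenever $p>2$ and $\varrho^2\le\pi_0^{1-2/p}/(p-1)$. Take $p=s+3$ and $\varrho^2=\pi_0/p$. If a value of $S$ has probability $w$, its density has mean $1$ and is at most $1/w$, so the right side is at most $w^{-2/p}$. Finally, $\mathbb E[w^{-2/p}]\le(\mathbb E[1/w])^{2/p}\le4$. ∎

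## 3 Ordered templates and the dichotomy

**Definition 3.1 (Ordered template).** An *ordered template* $\mathcal T$ consists of:

- a finite set $\Theta$ of *types*, with a distribution $\pi$ of full support;
- partitions $\mathcal P_1,\dots,\mathcal P_T$ of $\Theta$, where $\mathcal P_{t+1}$ refines $\mathcal P_t$;
- a distribution $\mathcal N$ on tuples $(t,f,\theta_1,\dots,\theta_k)\in[T]\times\mathcal F\times\Theta^k$.

The *phase* of a tuple is $t$. Its *cell* is $(t,f,B_1,\dots,B_k)$, where $B_i$ is the block of $\mathcal P_t$ containing $\theta_i$. We require the *marginal condition*: given the cell, each $\theta_i$ has law $\pi(\cdot\mid B_i)$.

Phases will be streamed in the order $T,\dots,1$. Thus $\mathcal P_t$ bounds what can be learned about a variable by watching it from phase $t$ to the end. Padded one-wise pairs correspond to $T=2$, with $\mathcal P_1$ trivial and $\mathcal P_2$ discrete.

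For $x:\Theta\to\Delta([q])$, let $x(B)$ be the average of $x$ under $\pi(\cdot\mid B)$. With both maxima taken over maps $\Theta\to\Delta([q])$, define
$$\beta(\mathcal T)=\max_p\mathbb E_{\mathcal N}f(p(\theta_1),\dots,p(\theta_k)),\qquad \gamma(\mathcal T)=\max_x\mathbb E_{\mathcal N}\bar f(x(B_1),\dots,x(B_k)).$$
The marginal condition gives $q^{-k}\le\beta(\mathcal T)\le\gamma(\mathcal T)$. Our threshold is
$$\alpha_{\rm str}(\mathcal F)=\inf_{\mathcal T}\ \beta(\mathcal T)/\gamma(\mathcal T).$$

**Observation 3.2.** *Without changing $\beta$ or $\gamma$, we may assume that $\gamma$ is attained by a deterministic labeling $x:\Theta\to[q]$.*

*Proof.* Given an optimal $x$, split each type $\theta$ into types $(\theta,\sigma)$ of mass $\pi(\theta)x(\theta)(\sigma)$, discarding those of mass zero. Pull back the partitions, and let $\mathcal N$ draw each $\sigma_i\sim x(\theta_i)$ independently. Averaging a map over $\sigma$ preserves both objectives, so $\beta$ and $\gamma$ are unchanged. The labeling $(\theta,\sigma)\mapsto\sigma$ attains $\gamma$. ∎

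The dichotomy rests on two lemmas.

**Lemma 3.3 (Hardness).** *For every ordered template $\mathcal T$ and $\epsilon>0$, the $(\beta(\mathcal T)+\epsilon,\gamma(\mathcal T)-\epsilon)$ problem requires $\Omega(\sqrt n)$ streaming space.*

**Lemma 3.4 (Algorithm).** *For every $\epsilon>0$ there are a computable integer $F(\epsilon)$ and an $O(\log n)$-space streaming algorithm whose output $\hat U$ satisfies the following with probability $2/3$. First, $\hat U\ge\mathrm{val}_\Psi-\epsilon$. Second, some ordered template with at most $F(\epsilon)$ types and phases has $\beta(\mathcal T)\le\mathrm{val}_\Psi+\epsilon$ and $\gamma(\mathcal T)\ge\hat U-\epsilon$.*

*Proof of Theorem 1.1.* Item 2 follows from Lemma 3.3, applied to a template whose ratio is close to the infimum.

For item 1, let $\alpha_\epsilon\in[\alpha_{\rm str},1]$ be the infimum restricted to templates with at most $F(\epsilon)$ types and phases. Output $\alpha_\epsilon(\hat U-\epsilon)-\epsilon$. This is at most $\beta(\mathcal T)-\epsilon\le\mathrm{val}_\Psi$, and at least $\alpha_\epsilon\mathrm{val}_\Psi-3\epsilon\ge(\alpha_\epsilon-3q^k\epsilon)\mathrm{val}_\Psi$. Rescaling $\epsilon$ gives item 1. Item 2 then forces $\alpha_\epsilon-3q^k\epsilon\le\alpha_{\rm str}\le\alpha_\epsilon$. Since $\alpha_\epsilon$ is definable in the decidable first-order theory of the reals, $\alpha_{\rm str}$ is computable to any precision.

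Finally, fix $\beta<\gamma$. If for every $\delta>0$ some template has $\beta(\mathcal T)\le\beta+\delta$ and $\gamma(\mathcal T)\ge\gamma-\delta$, then Lemma 3.3 gives the hardness alternative. Otherwise, fix a $\delta$ with no such template. Run Lemma 3.4 with $\epsilon=\delta/2$, and accept iff $\hat U\ge\gamma-\epsilon$. Its first guarantee handles $\mathrm{val}_\Psi\ge\gamma$, and its second handles $\mathrm{val}_\Psi\le\beta$. ∎

## 4 Templates are hard: Proving Lemma 3.3

Let $x$ be an optimal deterministic labeling. For each cell $c$, let $\mathcal N_c$ be the conditional law of $(\theta_1,\dots,\theta_k)$. Define another law $\mathcal Y_c$ as follows: draw $\mathbf a$ from a coupling attaining $\bar f(x(B_1),\dots,x(B_k))$, and then draw each $\theta_i$ from $\pi$ conditioned on $\theta_i\in B_i$ and $x(\theta_i)=a_i$. Both $\mathcal N_c$ and $\mathcal Y_c$ have marginals $\pi(\cdot\mid B_i)$. Put $\pi_0=\min_\theta\pi(\theta)$ and $\eta=\pi_0^k/2$.

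**Construction 4.1.** Let $\mathcal D$ be $\mathcal Y$ or $\mathcal N$, and let $K$ be a large constant. Give each variable $v$ an independent type $\theta_v\sim\pi$. Draw $M=Kn$ independent cells according to $\mathcal N$, and sort them by decreasing phase. For each cell $c=(t,f,B_1,\dots,B_k)$ in turn, choose a uniform tuple $\mathbf v$ of distinct variables, and append the constraint $(f,\mathbf v)$ with probability
$$\eta\,\mathcal D_c(\theta_{\mathbf v})\Big/\prod_i\pi(\theta_{v_i}).$$

**Claim 4.2.** *With probability $1-o(1)$, the value is at least $\gamma(\mathcal T)-\epsilon$ when $\mathcal D=\mathcal Y$, and at most $\beta(\mathcal T)+\epsilon$ when $\mathcal D=\mathcal N$.*

*Proof.* Condition on types whose frequencies are $\pi\pm o(1)$. Before sorting, the $M$ steps are independent and identically distributed. Fix an assignment, and let $p(\theta)$ be its empirical distribution on variables of type $\theta$. A step appends a constraint with probability $\eta\pm o(1)$. It appends a satisfied one with probability
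$$\eta\,\mathbb E_c\mathbb E_{\mathcal D_c}f(p(\theta_1),\dots,p(\theta_k))\pm o(1),$$
uniformly over assignments. For large $K$, Hoeffding's inequality and a union bound put all these counts within $\eta\epsilon M/4$ of their means. The double expectation is at most $\beta(\mathcal T)$ under $\mathcal N$. Under $\mathcal Y$ it equals $\gamma(\mathcal T)$ for the assignment $v\mapsto x(\theta_v)$. ∎

**Claim 4.3.** *For an algorithm with $1\le s\le\sqrt n$ bits of memory, the final states under $\mathcal Y$ and $\mathcal N$ have total variation distance $O(s/\sqrt n)$.*

*Proof.* Fix the sorted cells and any random string stored by the algorithm. We compare each $\mathcal D$ with a *reference* stream, in which $\mathcal D_c$ is replaced by the product of its marginals. There, the append probability is $b=\eta/\prod_i\pi(B_i)\in[\eta,\frac12]$ if $\theta_{v_i}\in B_i$ for all $i$, and zero otherwise.

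Let $S_e$ and $S'_e$ be the states after step $e$ in the $\mathcal D$ stream and the reference stream. If step $e$ has phase $t$, let $Z_e$ list the $\mathcal P_t$-blocks of all $n$ variables. Set
$$\Delta_e=\mathrm{KL}\big((Z_e,S_e)\,\|\,(Z_e,S'_e)\big),$$
with $Z_0=Z_1$, so that $\Delta_0=0$. Phases decrease, so $Z_e$ is a function of $Z_{e-1}$. Also, the reference append probability depends only on $Z_e$ and the fresh tuple $\mathbf v$. Data processing and the chain rule therefore give
$$\Delta_e\le\Delta_{e-1}+\mathbb E\,\mathrm{KL}\big(\mathrm{Bern}(a)\,\|\,\mathrm{Bern}(b)\big).$$
Here $a$ is the append probability given $(Z_e,S_{e-1},\mathbf v)$ in the $\mathcal D$ stream, and the expectation is over that stream. If the blocks of $\mathbf v$ do not match the cell, both probabilities are zero. Otherwise the divergence is at most $(a-b)^2/(b(1-b))\le2(a-b)^2/\eta$.

Condition on $Z_e$. The types remain independent, with atoms of probability at least $\pi_0$. Let $\varphi$ be their density given $S_{e-1}$. For a matching tuple, $a-b=\langle g,\varphi\rangle$, where
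$$g(\theta_{\mathbf v})=\eta\,\mathcal D_c(\theta_{\mathbf v})\Big/\prod_i\pi(\theta_{v_i})-b.$$
We have $|g|\le1$. Since $\mathcal D_c$ has marginals $\pi(\cdot\mid B_i)$, we also have $\mathbb E[g\mid\theta_{v_i}]=0$ for every $i$. Thus $g$ has no components of degree $0$ or $1$, and Cauchy–Schwarz gives
$$(a-b)^2\le\sum_{I\subseteq\mathbf v,\ |I|\ge2}\|\varphi^{=I}\|_2^2 .$$
The tuple $\mathbf v$ is independent of $\varphi$, and contains a given $I$ with probability at most $(k/n)^{|I|}$. By Lemma 2.2,
$$\Delta_e-\Delta_{e-1}\le\frac8\eta\sum_{\ell=2}^k\Big(\frac{k(s+3)}{\pi_0n}\Big)^\ell=O(s^2/n^2).$$
Hence $\Delta_M=O(s^2/n)$. The reference stream is the same for $\mathcal Y$ and $\mathcal N$, so Pinsker's inequality and the triangle inequality prove the claim. ∎

By Claim 4.2, a correct algorithm distinguishes the two streams with advantage $1/3-o(1)$. Claim 4.3 then gives $s=\Omega(\sqrt n)$, proving Lemma 3.3.

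## 5 The scheduling argument

An ordered template uses one global order of phases. Our constructions will only provide an order on the *slots* of each individual variable, numbered backward from the end of the stream.

**Definition 5.1 (Slotted template).** A *slotted template* $\mathcal S$ with $d$ slots and depth $R$ consists of:

- a finite type space $(\Theta,\pi)$ as before;
- partitions $\mathcal P_{j,r}$ for $j\in[d]$ and $r\in[R]$, where $\mathcal P_{j,r}$ refines $\mathcal P_{j',r'}$ whenever $j'\le j$ and $r'<r$;
- a distribution $\mathcal N$ on tuples $(f,\mathbf j,\boldsymbol\theta)\in\mathcal F\times[d]^k\times\Theta^k$.

The *$r$-cell* of a tuple is $(f,\mathbf j,B_1,\dots,B_k)$, where $\theta_i\in B_i\in\mathcal P_{j_i,r}$. We require the marginal condition for every $r$. Define $\beta(\mathcal S)$ and $\gamma(\mathcal S)$ as before, using $R$-cells.

**Lemma 5.2 (Scheduling).** *For all $d$ and $\epsilon>0$ there is a computable $R=R(d,\epsilon,q,k)$ with the following property. Every slotted template $\mathcal S$ with $d$ slots and depth $R$ yields an ordered template $\mathcal T$, with $R$ phases and at most $R|\Theta|$ types, such that*
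$$\beta(\mathcal T)\le\beta(\mathcal S)+\epsilon,\qquad\gamma(\mathcal T)\ge\gamma(\mathcal S).$$

Crucially, $R$ does not depend on $|\Theta|$.

*Proof.* Assume $d\ge2$, adding an unused slot if needed. Take $L$ large and $R=d^L$. Identify $[R]$ with $[d]^L$ in lexicographic order, and write $t_{<\ell}$ for the first $\ell-1$ digits of $t$.

*Types and partitions.* The new types are pairs $(\theta,u)$, where $\theta\sim\pi$ and $u$ is an independent uniform element of the set of strings over $[d]$ of length less than $L$. Such a type is active in the phases beginning with $u$, and the next digit of the phase selects its slot.

The blocks of $\mathcal P_t$ have the form $B\times\{u\}$. For $u$ of length $\ell-1$, the sets $B$ range over:

- the trivial partition of $\Theta$, if $t_{<\ell}<u$;
- the partition $\mathcal P_{t_\ell,\,t}$, if $t_{<\ell}=u$;
- the discrete partition, if $t_{<\ell}>u$.

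As $t$ increases, these cases occur in the order listed, and $t_\ell$ is nondecreasing during the second. Hence the partitions are nested.

*Tuples.* Call $t$ *good* if it contains every digit. For large $L$, at least half of all $t$ are good. Draw a uniform good $t$ and, independently, $(f,\mathbf j,\boldsymbol\theta)\sim\mathcal N$. For each $i$, independently choose a uniform $\ell_i$ with $t_{\ell_i}=j_i$. Output phase $t$, predicate $f$, and types $(\theta_i,t_{<\ell_i})$.

The new cell records exactly $t$, the $\ell_i$, and the old $t$-cell. Given $\mathbf j$, the variables $t$ and $\ell_i$ are independent of $(f,\boldsymbol\theta)$. The marginal condition is therefore inherited.

*The bound on $\gamma$.* Use an optimal $x$ for $\mathcal S$, ignoring $u$. The $R$-cell determines the $t$-cell, and by the marginal condition the block averages of $x$ are conditional expectations given the cell. By concavity of $\bar f$, every good phase contributes at least $\gamma(\mathcal S)$.

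*The bound on $\beta$.* Fix a map $p$ on the new types, and fix $\theta$ and $j$. Define
$$\bar p_t(\theta)=\frac1L\sum_{\ell}p(\theta,t_{<\ell}),\qquad \tilde p_{t,j}(\theta)=\frac dL\sum_{\ell}\mathbf 1[t_\ell=j]\,p(\theta,t_{<\ell}).$$
For good $t$, let $p_{t,j}(\theta)$ be the average of $p(\theta,t_{<\ell})$ over the $n_j$ positions with $t_\ell=j$.

For uniform $t\in[d]^L$, the vectors $(d\,\mathbf 1[t_\ell=j]-1)\,p(\theta,t_{<\ell})$ are martingale differences, so $\mathbb E\|\tilde p_{t,j}(\theta)-\bar p_t(\theta)\|_2^2\le d/L$. Also $\|\tilde p_{t,j}(\theta)-p_{t,j}(\theta)\|_1=|dn_j/L-1|$, and the right side has mean at most $\sqrt{d/L}$. Thus
$$\mathbb E\big[\|p_{t,j}(\theta)-\bar p_t(\theta)\|_1\ \big|\ t\text{ good}\big]\le2(\sqrt q+1)\sqrt{d/L}.$$
By multilinearity, the value of $p$ is $\mathbb E f(p_{t,j_1}(\theta_1),\dots,p_{t,j_k}(\theta_k))$. Replacing each $p_{t,j_i}$ by $\bar p_t$ changes this by at most $2k(\sqrt q+1)\sqrt{d/L}$, which is at most $\epsilon$ for large $L$. For each fixed $t$, the map $\bar p_t$ has value at most $\beta(\mathcal S)$. ∎

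## 6 The algorithm: Proving Lemma 3.4

We first express a linear program for bounded-degree instances in terms of local views. We then reduce the degree of an arbitrary instance in such a way that its views can be sampled in one pass.

### 6.1 Views

A *slotted instance of degree $d$* is an instance in which the occurrences of each variable $y$ are numbered $1,\dots,J_y$, with $J_y\le d$. We call these the slots of $y$.

For $0\le j\le J_y$, define *histories* $h_r(y,j)$ as follows. Let $h_0(y,j)=j$. For $r\ge1$, let $h_r(y,j)$ be a list describing the constraints in slots $1,\dots,j$ of $y$. Each entry records the predicate, the position of $y$, and the history $h_{r-1}(y',j'-1)$ for every other position, where that position is slot $j'$ of $y'$.

If a constraint $C$ has predicate $f$ and occupies slot $j_i$ of $y_i$, its *$r$-view* is
$$\omega_r(C)=\big(f,\ h_r(y_1,j_1-1),\dots,h_r(y_k,j_k-1)\big).$$
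There are finitely many $r$-views. By induction, $h_r(y,j)$ determines $h_{r-1}(y,j)$. Consequently:

> $(\ast)$ For $r\ge1$, the view $\omega_r(C)$ determines, for each $i$ and each slot $j\le j_i$ of $y_i$, the position of $y_i$ in the constraint in that slot and the $(r-1)$-view of that constraint.

**Lemma 6.1.** *For all $d,R$ there is a Lipschitz function $U$ on distributions of $(R+1)$-views with the following property. Let $\Phi$ be a slotted instance of degree $d$, and let $\mathcal V$ be the law of the $(R+1)$-view of a uniform constraint. Then $U(\mathcal V)\ge\mathrm{val}_\Phi$. Moreover, some slotted template with $d$ slots and depth $R$ has $\beta\le\mathrm{val}_\Phi$ and $\gamma\ge U(\mathcal V)$, and its number of types is computably bounded in terms of $\mathcal F,d,R$.*

*Proof.* Let $x$ map variables to $\Delta([q])$. For an $R$-view $\omega$, let $x(\omega,i)$ be the average of $x(y_i)$ over constraints with that view. Consider
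$$U_\Phi=\max_x\ \mathbb E_C\,\bar f_C\big(x(\omega_R(C),1),\dots,x(\omega_R(C),k)\big).$$
An ordinary assignment supplies a coupling for every view, so $U_\Phi\ge\mathrm{val}_\Phi$.

*Dependence on $\mathcal V$.* Let $\lambda$ assign to each $R$-view with predicate $f$ a point of $\Lambda_f$. Each slot of each variable then receives a vector in $\mathbb R^q$, according to its view and position. Let $G(y,j)$ be the largest coordinate of the sum of the vectors in the first $j$ slots of $y$, so $G(y,0)=0$. If $\Phi$ has $m$ constraints, then (2.1) and the minimax theorem give
$$U_\Phi=\min_\lambda\frac1m\sum_yG(y,J_y)=\min_\lambda\ \mathbb E_C\sum_{i}\big(G(y_i,j_i)-G(y_i,j_i-1)\big).$$
By $(\ast)$, the last sum is a function $g_\lambda$ of $\omega_{R+1}(C)$. It is bounded in terms of $\mathcal F$ alone. So $U(\mathcal V)=\min_\lambda\mathbb E_{\mathcal V}\,g_\lambda$ is Lipschitz in total variation and equals $U_\Phi$.

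*The template.* The type of a variable is the list of its (position, $R$-view) pairs, in slot order. Let $\pi$ be the law of the type of a uniform variable. Let $\mathcal N$ record the predicate, slots, and types of a uniform constraint. In $\mathcal P_{j,r}$, group the types having a $j$-th slot by the position and $r$-view in that slot, and make all other types singletons. The refinement condition follows from $(\ast)$.

The $r$-cell of a constraint carries the same information as its $r$-view. For a fixed $r$-view and position $i$, the map $C\mapsto y_i$ is a bijection from constraints with that view to variables whose type lies in $B_i$. This proves the marginal condition.

A map on types gives an independent random assignment of the variables, so $\beta\le\mathrm{val}_\Phi$. Averaging an optimal $x$ over the variables of each type preserves every $x(\omega,i)$, so $\gamma\ge U_\Phi$. ∎

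### 6.2 Reducing the degree

Fix $\delta>0$ and integers $K>24k^2\delta^{-2}\ln q$ and $A\ge20k/\delta$. Put $d=K2^A$. Repeat each input constraint $K$ times, and continue to call the instance $\Psi$ and its length $m$. Each variable $v$ that appears now has degree $D_v\ge K$. Number its occurrences $1,\dots,D_v$ *from the end of the stream*.

Choose a uniform *offset* $o\in\{0,\dots,A-1\}$. Set $b_g=K2^{o+Ag}$ for $g\ge0$, and $b_{-1}=0$. *Generation $g$* of $v$ consists of its occurrences with numbers in $(b_{g-1},b_g]$. Cut it into consecutive *buckets* $1,2,\dots$ of width $w_g$, where $w_0=1$ and $w_g=b_{g-1}/K$ for $g\ge1$. Since $b_g\le dw_g$, a generation has at most $d$ buckets. Only the last bucket of $v$ can be incomplete.

For an occurrence $e$ in bucket $j$ of its generation, define a random history $H_r(e)$. Let $H_0(e)=j-1$. For $r\ge1$, draw one uniform occurrence from each of buckets $1,\dots,j-1$ of that generation. For each one, record its predicate, its position, and independent samples $H_{r-1}(e')$ for the other occurrences $e'$ in its constraint.

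Let $\mathcal W$ be the law of $(f,H_{R+1}(e_1),\dots,H_{R+1}(e_k))$ for a uniform constraint with predicate $f$ and occurrences $e_1,\dots,e_k$, the $k$ samples being independent.

**Lemma 6.2.** *With probability at least $0.9$ over the offset, the following holds. For every $R$, there are slotted instances $\Phi$ of degree $d$ whose $(R+1)$-view laws are arbitrarily close to $\mathcal W$, and which satisfy $\mathrm{val}_\Psi\le\mathrm{val}_\Phi\le\mathrm{val}_\Psi+2\delta$.*

*Proof.* Call an occurrence *stale* if it is outside the last generation of its variable. For each offset, the number of stale occurrences of $v$ is the largest $b_g$ below $D_v$. The positive boundaries for different offsets are distinct numbers of the form $K2^i$, so these counts sum to at most $2D_v$. The expected fraction of constraints with a stale occurrence is thus at most $2k/A$. With probability $0.9$ it is at most $\delta$. Fix such an offset.

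Let $N\to\infty$, with $\Psi$ fixed. Make $N$ copies of every constraint. For every nonempty generation $g$ of $v$, create a *cloud* of $Nw_g$ new variables. For each bucket $j$ of that generation, independently choose a uniform injection from the copies of its occurrences into the cloud. An occurrence copy becomes slot $j$ of its image. Complete buckets give bijections, so this defines a slotted instance $\Phi$ of degree $d$.

*Value.* Assignments lift, so $\mathrm{val}_\Phi\ge\mathrm{val}_\Psi$. Conversely, fix an assignment to the clouds. Its expected value is computed by giving each occurrence, independently, the empirical distribution on its cloud. Using the last cloud of each variable throughout changes only constraints with a stale occurrence. So the expected value is at most $\mathrm{val}_\Psi+\delta$.

Expose the $kNm$ images one at a time. Swapping two images affects at most two constraints. By Azuma's inequality, the value exceeds its mean by $\delta$ with probability at most $\exp(-\delta^2Nm/(8k))$. The clouds of $v$ contain at most $N(1+2D_v/K)\le3ND_v/K$ variables, so there are at most $q^{3Nkm/K}$ assignments. By the choice of $K$, a union bound gives $\mathrm{val}_\Phi\le\mathrm{val}_\Psi+2\delta$ with probability $1-o(1)$.

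*Views.* Exploring the view of a uniform constraint copy exposes a bounded number of images and preimages. Each is within $O(1/N)$ of an independent uniform choice, and the exploration revisits a variable or constraint copy with probability $O(1/N)$. Its law therefore tends to $\mathcal W$. The same argument shows that two independent starting constraints give asymptotically independent views. By Chebyshev's inequality, the empirical view law converges to $\mathcal W$ in probability. ∎

The instance $\Phi$ is used only in the analysis, so its size is irrelevant.

### 6.3 Sampling views in one pass

**Lemma 6.3.** *For fixed $d,R$ and $\zeta>0$, an $O(\log n)$-space streaming algorithm outputs a sample whose law is within total variation distance $\zeta$ of $\mathcal W$.*

*Proof.* We define a procedure $\mathsf{Track}_r(e)$, started when an occurrence $e$ of a variable $v$ is read. It counts the later occurrences of $v$. When the stream ends, it therefore knows the number, generation, and bucket of $e$. For $r=0$ this determines $H_0(e)$.

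For $r\ge1$, it also maintains $Q$ independent reservoirs, each holding a uniform later occurrence of $v$. When a reservoir takes an occurrence $e'$, it discards its old data and stores the new predicate and position. It starts $\mathsf{Track}_0(e')$, and starts $\mathsf{Track}_{r-1}$ on each other occurrence in the same constraint, with fresh randomness.

At the end, suppose $e$ lies in bucket $j$ of generation $g$. For each bucket $j'<j$ of that generation, use the first reservoir whose occurrence lies in that bucket, and fail if there is none. The bucket is complete, so it contains at least a $w_g/b_g\ge1/d$ fraction of the later occurrences. It is missed with probability at most $(1-1/d)^Q$. Given which reservoirs fall in which buckets, the selected occurrences are independent and uniform, as $H_r(e)$ requires.

At the top level, reservoir-sample a constraint and run $\mathsf{Track}_{R+1}$ on its $k$ occurrences. The ideal sample makes a number of bucket draws that is bounded independently of $Q$. For a large constant $Q$, the output can thus be coupled to agree with it except with probability $\zeta$. (On failure, output any view.) Only a constant number of counters and variable names are stored at a time. ∎

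*Proof of Lemma 3.4.* Take $\delta=\epsilon/3$, choose $K,A,d$ as above, and take $R=R(d,\delta,q,k)$ from Lemma 5.2. Choose the offset, and run a constant number of independent samplers with sufficiently small $\zeta$. Output $\hat U=U(\hat{\mathcal W})$, where $\hat{\mathcal W}$ is the empirical law of the samples. There are finitely many views and $U$ is Lipschitz, so we can ensure $|\hat U-U(\mathcal W)|\le\delta$ with probability $0.9$.

Hence, with probability $0.8$, Lemma 6.2 supplies an instance $\Phi$ whose view law $\mathcal V$ has $|\hat U-U(\mathcal V)|\le2\delta$. Lemma 6.1 gives $\hat U\ge\mathrm{val}_\Psi-2\delta$. It also gives a slotted template of bounded size with $\beta\le\mathrm{val}_\Psi+2\delta$ and $\gamma\ge\hat U-2\delta$. Applying Lemma 5.2 completes the proof. ∎

## 7 Symmetric Boolean predicates: Proving Theorem 1.2

In this section and the next, the partitions $\mathcal P_{j,r}=\mathcal P_j$ do not depend on $r$, and $\mathcal P_{j+1}$ refines $\mathcal P_j$. Such a slotted template has every depth, so Lemma 5.2 applies to it for every $\epsilon$.

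We need a variable that is biased toward its hidden value, although its future never helps to predict whether the present literal is true. We achieve this with runs of alternating sign, whose weights change geometrically.

**Lemma 7.1.** *Suppose every coordinate of $\mathcal D_Y$ and of $\mathcal D_N$ has mean $\mu$, where $0<|\mu|<1$. For every $d$, there is such a slotted template for $f$ on literals with $\gamma\ge\gamma_f(\mathcal D_Y)$ and $\beta\le\beta_f(\mathcal D_N)+k/d$.*

*Proof.* Put $\vartheta=(1-|\mu|)/(1+|\mu|)$. Draw an integer $b\ge1$ with probability proportional to $\vartheta^b$. Its type is $(\min\{b,d\},(-1)^b)$, and its label is $x(b)=\mathrm{sign}(\mu)(-1)^b$. For $j\in[d]$, let $\mathcal P_j$ have the block $\{b\ge j\}$, with all other types singletons. In slot $j$, a variable appears with sign $(-1)^j$.

Given $b\ge j$, the difference $b-j$ is even with probability $1/(1+\vartheta)=(1+|\mu|)/2$. Therefore
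$$\mathbb E\big[(-1)^jx(b)\ \big|\ b\ge j\big]=\mu. \tag{7.1}$$

To sample from $\mathcal N$, draw independent uniform slots $j_1,\dots,j_k\in[d]$ and an independent $\mathbf a\sim\mathcal D_N$. Then draw the $b_i$ independently, conditioned on $b_i\ge j_i$ and $(-1)^{j_i}x(b_i)=a_i$. The cell is determined by $\mathbf j$, and (7.1) gives the marginal condition. In every cell, the literals have mean $\mu$ under $x$. So $\mathcal D_Y$ is an available coupling, and $\gamma\ge\gamma_f(\mathcal D_Y)$.

Now fix a map $p$ from types to $[-1,1]$. Given $\mathbf a$, the pairs $(j_i,b_i)$ are independent. The $i$-th literal has mean $a_iz_{a_i}$, where
$$z_\pm=\mathbb E[x(b_i)p(b_i)\mid a_i=\pm1].$$
For one value of $a_i$, the integer $b_i$ is distributed as $j+2G$, and for the other as $j+1+2G$. Here $j$ is uniform in $[d]$, and $G\ge0$ is an independent geometric variable with ratio $\vartheta^2$. These laws are within total variation distance $1/d$, so $|z_+-z_-|\le2/d$. The value of $p$ is therefore at most $\mathbb E_{\mathcal D_N}f(z_+\mathbf a)+k/d\le\beta_f(\mathcal D_N)+k/d$. ∎

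*Proof of Theorem 1.2.* Take any pair in (2.2), and average both distributions over the transitive group. This preserves $\beta_f$ and $\gamma_f$, and makes all coordinate means equal. Mixing in an arbitrarily small amount of a common product distribution ensures $0<|\mu|<1$. Lemmas 7.1 and 5.2 now give $\alpha_{\rm str}\le\alpha(f)$. The reverse inequality follows from the sketching algorithm and Theorem 1.1. The values for Max-$k$AND are those of [Sin22, BHP+22]. ∎

## 8 Monarchy is approximation-resistant: Proving Theorem 1.3

Call $y_0$ the *president* and the other $\nu=k-1\ge4$ inputs *citizens*. Set
$$w=2^{\nu-1}-1,\qquad a=\frac1{2^{\nu-1}-\nu},\qquad c=\frac{1+(\nu-1)a}{\nu}=\frac{wa}{\nu}.$$
Then $0<a<c<1$. We first construct a hard pair for sketching, in the spirit of [CGS+22]. We need the extra property that the president is independent in the No distribution.

**Lemma 8.1.** *We have $\overline{\mathrm{Mon}}_k(-a,c,\dots,c)=1$. Moreover, some $\mathcal D\in\Delta(\{\pm1\}^\nu)$ with all means equal to $c$ satisfies $\mathbb E_{\boldsymbol\tau\sim\mathcal D}\,\mathrm{Mon}_k(-az,z\boldsymbol\tau)=\frac12$ for every $z\in[-1,1]$.*

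*Proof.* With probability $(1+a)/2$, make the president false and all citizens true. Otherwise, make the president and one uniform citizen true, and the rest false. This always satisfies the predicate and has the required means.

Let $e_j$ be the $j$-th elementary symmetric polynomial in the citizens. Then
$$2^{\nu-1}(2\,\mathrm{Mon}_k-1)=y_0\Big(w-\sum_{j\ge2\text{ even}}e_j\Big)+\sum_{j\text{ odd}}e_j .$$
Give $\mathcal D$ the density $1+ce_1+\kappa_2e_2+\kappa_3e_3$ relative to the uniform distribution, where $\kappa_2=2/\nu^2$ and $\binom\nu3\kappa_3=-a\binom\nu2\kappa_2$. At $(-az,z\boldsymbol\tau)$, the expression above has expectation
$$(\nu c-aw)z+\Big(a\tbinom\nu2\kappa_2+\tbinom\nu3\kappa_3\Big)z^3=0.$$
It remains to check nonnegativity. We have $e_2=(e_1^2-\nu)/2$ and $|\kappa_3e_3|\le a$. Completing the square shows that the density is at least $1-1/\nu-(\nu c)^2/4-a$. For $\nu\ge5$ this is positive, since $a\le1/11$ and $\nu c\le15/11$. For $\nu=4$, the density at $e_1=4,2,0,-2,-4$ equals $\frac{53}{16},\frac{63}{32},\frac34,\frac1{32},\frac3{16}$, respectively. ∎

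**Types.** Let $\vartheta=(1-c)/(1+c)$ and $s_\ell=(-1)^\ell$. A variable follows the Markov chain below, for levels $\ell=1,\dots,L$. It starts at $\mathsf P_1$ and eventually stops with a label $x\in\{\pm1\}$.

| State | Role | Sign | Weight | Mean | Successors |
|---|---|---|---|---|---|
| $\mathsf P_\ell$ | president | $-s_\ell$ | $\vartheta^{-\ell}/w$ | $as_\ell$ | $\mathsf C_\ell$, or $\mathsf U_\ell$ |
| $\mathsf U_\ell$ | president | $s_\ell$ | $\vartheta^{-\ell}/w$ | $-as_\ell$ | $\mathsf P_\ell$, or stop with $x=-s_\ell$ |
| $\mathsf C_\ell$ | citizen | $s_\ell$ | $\vartheta^{-\ell}$ | $cs_\ell$ | $\mathsf P_{\ell+1}$, or stop with $x=s_\ell$ |

As an exception, the successors of $\mathsf C_L$ are the two stops $x=\pm1$. The mean of a stop is its label. Every state's mean lies strictly between the means of its successors, so unique transition probabilities make the mean a martingale. The chain has finite expected length. Given any initial segment, $\mathbb E[x]$ is the mean of the current state.

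A type consists of $x$ and the first $d$ states, or all states if there are fewer. Slot $j$ is step $j$. The partition $\mathcal P_j$ groups types having at least $j$ steps by their first $j$ states, and makes the others singletons.

**Tuples.** For either role, a *random occurrence* is a pair (type, step) in that role, chosen with probability proportional to $\pi(\text{type})$ times the weight of the step. Its literal carries the sign of the step. Given the step and block, the type has the conditional prior. Under $x$, the literal then has mean $-a$ for a president and $c$ for a citizen, whatever the step and block.

To sample from $\mathcal N$, draw a random president occurrence and an independent $\boldsymbol\tau\sim\mathcal D$. Then draw independent citizen occurrences, the $i$-th conditioned on its literal having value $\tau_i$ under $x$. That value is independent of the step and block, so the marginal condition holds. Lemma 8.1 gives $\gamma=1$.

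**Lemma 8.2.** *For this template, $\limsup_{d\to\infty}\beta\le\frac12+O(1/L)$.*

*Proof.* As $d\to\infty$, the occurrence laws converge in total variation to those for complete paths. It therefore suffices to bound the value of a map $p$ from complete labeled paths to $[-1,1]$.

Let $V_\ell$ be the probability of visiting $\mathsf C_\ell$. For $\ell<L$, a path at $\mathsf C_\ell$ either reaches $\mathsf C_{\ell+1}$, with mean $-cs_\ell$, or stops with $x=s_\ell$. The martingale property gives $V_{\ell+1}=\vartheta V_\ell$. So every level has the same expected citizen weight $W=V_1/\vartheta$, independent of $L$.

From $\mathsf P_\ell$, the chain moves to $\mathsf C_\ell$ with probability $\xi=2a/(a+c)$. The expected total number of visits to $\mathsf P_\ell$ and $\mathsf U_\ell$ is thus $V_\ell(2/\xi-1)=V_\ell w/\nu$. So every level has expected president weight $W/\nu$.

Let $W_+$ and $W_-$ be the total weights of a path's citizen steps whose literals are true and false under $x$. Then $\mathbb E W_\pm=\frac{1\pm c}2LW$. Define $z_\pm=\mathbb E[W_\pm xp]/\mathbb E W_\pm$. Given $\tau_i$, the $i$-th citizen literal has mean $\tau_iz_{\tau_i}$ under $p$.

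If the last citizen step has level $b<L$, then $x=s_b$, and
$$W_+=\vartheta^{-b}+\vartheta^{-(b-2)}+\cdots,\qquad W_-=\vartheta^{-(b-1)}+\vartheta^{-(b-3)}+\cdots,$$
with the sums running over levels at least $1$. Hence $|\vartheta W_+-W_-|\le1$. Paths reaching $\mathsf C_L$ have probability $W\vartheta^L$ and citizen weight at most $\vartheta^{-L}/(1-\vartheta)$. Altogether, $\mathbb E|\vartheta W_+-W_-|=O(1)$. Since $\vartheta\,\mathbb E W_+=\mathbb E W_-$, we obtain $|z_+-z_-|=O(1/L)$.

Every visit to $\mathsf P_\ell$ is followed by $\mathsf U_\ell$ or $\mathsf C_\ell$. On every path, the signed president weight is therefore $-1/w$ times the signed citizen weight. So under $p$, the president literal has mean
$$-\frac\nu w\Big(\frac{1+c}2z_+-\frac{1-c}2z_-\Big)=-az_++O(1/L).$$
Given $\boldsymbol\tau$, all positions are independent. The value of $p$ is thus $\mathbb E\,\mathrm{Mon}_k(-az_+,z_+\boldsymbol\tau)+O(1/L)$, which is $\frac12+O(1/L)$ by Lemma 8.1. ∎

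Taking $L$ large, then $d$ large, and applying Lemmas 5.2 and 3.3 proves Theorem 1.3.

## 9 Streaming beats sketching: Proving Theorem 1.4

Call $c$ the *color* of the rainbow predicate $f_c$.

**The sketching bound.** Choose a uniform ordering $(a,a',c)$ of $\mathbb Z_3$. Let $\mathcal D_Y$ output $(f_c,(a,a'))$, and let $\mathcal D_N$ output $(f_c,(a,a))$. The marginals match, and $\gamma=1$. Given $a$, a map $p$ has value $\rho(1-\rho)\le\frac14$ under $\mathcal D_N$, where $\rho=p(a)(a)$. Theorem 2.1 gives the bound.

**The streaming bound.** The point is that a variable seen with two colors has revealed its value. Fix an ordered template with an optimal deterministic labeling $x$, and write $\gamma=1-\varepsilon$. Let $\sigma$ be the probability that $x$ satisfies a tuple drawn from $\mathcal N$.

A *random endpoint* $(t,c,\theta)$ consists of the phase, the color, and a uniformly chosen one of the two types of such a tuple. Let $b=\Pr[x(\theta)=c]$. In a cell with color $c$, the value of $\bar f_c$ is at most $1-x(B_i)(c)$ for each $i$. Hence $b\le\varepsilon$.

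**Claim 9.1.** $16\beta\ge4-2\varepsilon+\sigma$.

*Proof.* Give each type its label with probability $1/2$, and each other value with probability $1/4$. For color $2$, the label pairs $(0,1),(0,0),(0,2),(2,2)$ are then satisfied with probabilities $5/16,4/16,3/16,2/16$. By symmetry, sixteen times this probability is always $2$, plus the number of labels different from the color, plus $1$ if $x$ satisfies the constraint. Taking expectations gives $16\beta\ge2+2(1-b)+\sigma$. ∎

**Claim 9.2.** $\beta\ge\frac12-4\varepsilon-\sigma$.

*Proof.* Consider a cell with color $c$, and let $a,a'$ be the other two values. Write $\mu_i=x(B_i)$, and let $\sigma'$ be the probability that $x$ satisfies the tuple given this cell. The marginal condition gives $\sigma'\ge\mu_1(a')+\mu_2(a)-1$. Therefore
$$\bar f_c(\mu_1,\mu_2)\le\mu_1(a)+\min\{\mu_1(a'),\mu_2(a)\}\le\mu_1(a)+\tfrac12(1+\sigma').$$
The same holds with the values or positions exchanged. For a block $B$, put $\delta_c(B)=\max\{0,\ \frac12-\min_{a\ne c}x(B)(a)\}$. Averaging over cells, the block $B$ of a random endpoint satisfies
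$$\mathbb E\,\delta_c(B)\le\varepsilon+\sigma/2. \tag{9.1}$$

Define the *load* $w_{t,c}(\theta)=\Pr[\text{the endpoint is }(t,c,\theta)]/\pi(\theta)$. By the marginal condition, it is constant on blocks of $\mathcal P_t$. For each type, process its loads in lexicographic order of $(t,c)$, using the cancellation rule of Boyer and Moore [BM91]. That is, keep a pile of load, all of one color. Incoming load of another color cancels an equal amount of the pile for as long as possible. All uncancelled incoming load joins the pile.

Let $m_{t,c,a}(\theta)$ be the amount of incoming load at $(t,c)$ that cancels pile load of color $a\ne c$. It depends only on loads of phase at most $t$, so it is constant on blocks of $\mathcal P_t$. Also,
$$\sum_am_{t,c,a}\le w_{t,c},\qquad\sum_{t,c}m_{t,c,a}\le\sum_tw_{t,a}.$$
Put $\kappa=\mathbb E_\pi\sum_{t,c,a}m_{t,c,a}$, and let $B_t$ be the $\mathcal P_t$-block of $\theta$. Using these inequalities and (9.1),
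$$b\ \ge\ \mathbb E_\pi\sum_{t,c,a}m_{t,c,a}\,\mathbf 1[x(\theta)=a]\ =\ \mathbb E_\pi\sum_{t,c,a}m_{t,c,a}\,x(B_t)(a)\ \ge\ \frac\kappa2-\varepsilon-\frac\sigma2 .$$
Hence $\kappa\le4\varepsilon+\sigma$.

Let $c(\theta)$ be the final color of the pile, chosen arbitrarily if the pile is empty. All load of other colors is cancelled, and the expected cancelled load is $2\kappa$. So a random endpoint has $c=c(\theta)$ with probability at least $1-2\kappa$.

Now assign each type a uniform value other than $c(\theta)$. A constraint is satisfied with probability $1/2$ if both its endpoints have $c(\theta)=c$, and with probability $1/4$ if exactly one does. Thus $\beta\ge\frac12(1-2\kappa)\ge\frac12-4\varepsilon-\sigma$. ∎

Adding the two claims gives $17\beta\ge\frac92-6\varepsilon$. Claim 9.1 alone gives $8\beta\ge2-\varepsilon$. Twice the first inequality plus three times the second is $58\beta\ge15(1-\varepsilon)=15\gamma$. This holds for every template, so $\alpha_{\rm str}\ge15/58$, proving Theorem 1.4.

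## 10 Conclusions and future directions

Theorem 1.1 gives the streaming threshold of every CSP, but two finer questions remain. First, our separation uses an alphabet of size three, and our equality theorem uses symmetry.

**Open Problem 1.** *Do the streaming and sketching thresholds agree for every Boolean predicate applied to literals?*

Second, the sketching criterion of [CGSV24] can be decided exactly. Ours is an infimum over templates of unbounded size, and the bound $F(\epsilon)$ from our proof is of tower type.

**Open Problem 2.** *Given $\mathcal F$ and rational $\beta<\gamma$, can one decide which alternative of Theorem 1.1 holds? What is the exact streaming threshold of the rainbow family?*

## References

[ABF26] A. Azarmehr, S. Behnezhad, S. Ferrante. Single-pass streaming CSPs via two-tier sampling. arXiv:2604.01575.

[AMS99] N. Alon, Y. Matias, M. Szegedy. The space complexity of approximating the frequency moments. *JCSS* 58(1), 1999.

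[BHP+22] J. Boyland, M. Hwang, T. Prasad, N. Singer, S. Velusamy. On sketching approximations for symmetric Boolean CSPs. APPROX 2022. arXiv:2112.06319.

[BM91] R. Boyer, J S. Moore. MJRTY: A fast majority vote algorithm. In *Automated Reasoning: Essays in Honor of Woody Bledsoe*, 1991.

[CGS+22] C.-N. Chou, A. Golovnev, A. Shahrasbi, M. Sudan, S. Velusamy. Sketching approximability of (weak) monarchy predicates. arXiv:2205.02345.

[CGSV21] C.-N. Chou, A. Golovnev, M. Sudan, S. Velusamy. Approximability of all Boolean CSPs with linear sketches. arXiv:2102.12351v7.

[CGSV24] C.-N. Chou, A. Golovnev, M. Sudan, S. Velusamy. Sketching approximability of all finite CSPs. *JACM* 71(2), 2024.

[CGV20] C.-N. Chou, A. Golovnev, S. Velusamy. Optimal streaming approximations for all Boolean Max-2CSPs and Max-$k$SAT. FOCS 2020.

[Dru13] A. Drucker. High-confidence predictions under adversarial uncertainty. *ACM Trans. Comput. Theory* 5(3), 2013.

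[FMW25] Y. Fei, D. Minzer, S. Wang. A dichotomy theorem for multi-pass streaming CSPs. Preprint, 2025; STOC 2026.

[FMW26] Y. Fei, D. Minzer, S. Wang. Near-optimal space lower bounds for streaming CSPs. arXiv:2604.01400.

[GHM+11] V. Guruswami, J. Håstad, R. Manokaran, P. Raghavendra, M. Charikar. Beating the random ordering is hard: Every ordering CSP is approximation resistant. *SIAM J. Comput.* 40(3), 2011.

[GKK+08] D. Gavinsky, J. Kempe, I. Kerenidis, R. Raz, R. de Wolf. Exponential separation for one-way quantum communication complexity, with applications to cryptography. *SIAM J. Comput.* 38(5), 2008.

[GVV17] V. Guruswami, A. Velingker, S. Velusamy. Streaming complexity of approximating Max 2CSP and Max Acyclic Subgraph. APPROX 2017.

[KKS15] M. Kapralov, S. Khanna, M. Sudan. Streaming lower bounds for approximating MAX-CUT. SODA 2015.

[OD14] R. O'Donnell. *Analysis of Boolean Functions.* Cambridge University Press, 2014.

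[Sin22] N. Singer. *On streaming approximation algorithms for constraint satisfaction problems.* Undergraduate thesis, 2022. arXiv:2304.06664.

[Sin25] N. Singer. Nine lower bound conjectures on streaming approximation algorithms for CSPs. arXiv:2510.10714.

[SSSV25] R. Saxena, N. Singer, M. Sudan, S. Velusamy. Streaming algorithms via local algorithms for maximum directed cut. SODA 2025.

[STV26] N. Singer, M. Tulsiani, S. Velusamy. Optimal single-pass streaming lower bounds for approximating CSPs. arXiv:2604.08731.

[Tre01] L. Trevisan. Non-approximability results for optimization problems on bounded degree instances. STOC 2001.
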